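\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\G}{\Gamma}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\be}{{\mathbf e}}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title[Speed functions of solvable groups]
{Speed functions of solvable groups and their dependence on the generating set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the speed functions of symmetric random walks on infinite groups are, up to multiplicative constants, exactly the concave functions above $\sqrt n$, and that all of them occur on $3$-solvable groups. We also construct a solvable group on which two simple random walks have different speed exponents.
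\end{abstract}

\maketitle

\section{Introduction}

Let $Z_n$ be the random walk on a finitely generated group with step distribution $\mu$. In this paper a step distribution is always symmetric and its support generates the group. The speed of the walk is the expected word length $L_\mu(n)=\E|Z_n|$, and $H_\mu(n)$ is the Shannon entropy of $Z_n$. We write $f\asymp g$ when $f(n)/g(n)$ lies between two positive constants for all integers $n\geq1$. The class of $L_\mu$ does not depend on the word metric. Two basic questions are which classes occur, and whether the class is determined by the group when $\mu$ has finite support.

For the first question, the speed is subadditive, and on an infinite group it is at least a multiple of $\sqrt n$ (Lee-Peres \cite{LP}, following an argument of Erschler). Iterated wreath products have speed $n^{1-2^{-i}}$ (Erschler \cite{E1} \cite{E}), and regular functions between $n^{3/4}$ and $n^\lambda$, $\lambda<1$, were realized by Amir-Vir\'ag \cite{AV}. Brieussel \cite{B} proved that every $\lambda\in[\frac12,1]$ is the upper speed exponent $\limsup\frac{\log L_\mu(n)}{\log n}$ of a walk on a solvable group.

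The strongest results we know of are those of Brieussel-Zheng \cite{BZ}. If $f(n)/\sqrt n$ and $n/f(n)$ are non-decreasing, they find a $4$-solvable group and a measure on it with $L_\mu\asymp H_\mu\asymp f$. On $3$-solvable groups they realize the speeds $f$ for which $f(n)/(\sqrt n\log^{1+\e}n)$ and $n^{3/4}/f(n)$ are non-decreasing. Our first theorem removes the monotonicity of $f(n)/\sqrt n$, and so answers the first question completely.

\begin{theorem}\label{all}
For a positive function $f$ on the positive integers, the following are equivalent.
\begin{enumerate}
\item There is an infinite group with a finitely supported step distribution $\mu$ such that $L_\mu\asymp f$.
\item There is a concave function $f_0$ on $[0,\infty)$ with $f_0(x)\geq\sqrt x$ and $f_0\asymp f$.
\item There is an infinite $2$-generated $3$-solvable group on which every step distribution $\mu$ with finite second moment satisfies $L_\mu\asymp H_\mu\asymp f$.
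\end{enumerate}
\end{theorem}

The derived length in (3) is optimal, as there are only countably many finitely generated metabelian groups (Hall \cite{Ha}). For a function outside the range of \cite{BZ}, take $f(x)=\sqrt x+\sum_s\min(x,n_s)/\log n_s$ with $n_1=2$ and $n_{s+1}=2^{n_s}$. The corresponding walk is almost ballistic at time $n_s$ and diffusive at time $n_s^2$.

The second question is recorded as open in \cite[Section 3.1]{B} and in the introduction of \cite{BZ}, and to our knowledge it has remained so. The analogous question for the return probability has a positive answer (Pittet-Saloff-Coste \cite{PS}). For the speed the answer is negative, already at the level of exponents. Denote by $L_S$ the speed for the uniform measure on a finite symmetric generating set $S$.

\begin{theorem}\label{unstable}
There is $\lambda_0<1$ such that for every $\lambda\in[\lambda_0,1)$ there exists a $6$-solvable group with two finite symmetric generating sets $S$ and $S'$ satisfying
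$$L_S(n)\asymp n^\lambda\qquad\text{and}\qquad L_{S'}(n)\geq n^{\lambda+\frac{1-\lambda}5}\ \text{ for all large }n.$$
\end{theorem}

\begin{corollary}
Neither the upper nor the lower speed exponent of simple random walk is an invariant of the group, even among solvable groups. In particular they are not quasi-isometry invariants of Cayley graphs.
\end{corollary}

Theorem \ref{unstable} does not decide whether the entropy or the Liouville property can depend on the generating set. See Gournay \cite{G} for recent work on the latter problem.

Both theorems use diagonal products of permutational wreath products $\G\wr_XQ$, where $Q$ is the lamplighter group and $X$ is a finite Schreier graph made of segments of length $m$. With $\G=\Z/3\Z$, such a factor contributes $\min(n/m,|X|)$ to the speed, and Theorem \ref{all} follows by superposing these functions. For Theorem \ref{unstable}, each lamp records large integers at the points of a random path in $\Z^{10}$. Extra generators of $\G$ write such data quickly when they form the diagonal of a matrix of small rank with zeros at prescribed places. Whether such a matrix exists depends on the covariance of the path, hence on the generating set.

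Several ingredients come from earlier work. Diagonal products in which the lamp generators are placed far apart are due to Brieussel \cite{B}. Writing many lamps in one sweep, and isolating a factor by commutators, are ideas of \cite{BZ}. Inverted orbits were used for growth by Bartholdi-Erschler \cite{BE}, and for speed and entropy by Amir-Vir\'ag \cite{AV}. Our graphs $X$ are variants of de Bruijn graphs, which are Schreier graphs of $Q$ by Grigorchuk-Leemann-Nagnibeda \cite{GLN}. That integer lamps make the speed exceed the entropy goes back to Erschler \cite{E}, see also Amir \cite{A}. Shortening chosen elements in an overgroup is in the spirit of Olshanskii-Osin \cite{OO}, and our rank argument is the one behind Haemers' bound on the Shannon capacity \cite{H}.

Section \ref{s2} defines the groups and estimates their metric. Section \ref{s3} contains three estimates on random walks. Theorems \ref{all} and \ref{unstable} are proved in sections \ref{s4} and \ref{s5}. The letters $c,C$ denote positive constants which may change from line to line, and $[x,y]=xyx^{-1}y^{-1}$.

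\section{Local properties of permutational wreath products}\label{s2}

\subsection{Schreier graphs of the lamplighter group}\label{blocks}

If a group $Q$ acts on a set $X$, we write $\G\wr_XQ=(\bigoplus_X\G)\rtimes Q$, with the lamp-group on the left. The function equal to $\gamma$ at $x$ and trivial elsewhere is $\gamma\delta_x$, and $g(\gamma\delta_x)g^{-1}=\gamma\delta_{gx}$ for $g\in Q$. From now on $Q=\Z/2\Z\wr\Z$, generated by the shift $t$ and the switch $a$. Put $a_l=t^lat^{-l}$.

Let $m\geq2$ and $1\leq h\leq\infty$. Let $V$ be the $\F_2$-vector space with basis $(e_j)$ indexed by $\Z/h\Z$ (by $\Z$ if $h=\infty$), and let $\sigma$ be the linear map $e_j\mapsto e_{j+1}$. On $X=\{0,\dots,m-1\}\times V$ set
$$t(i,u)=\begin{cases}(i+1,u)&\text{if }i<m-1,\\(0,\sigma u)&\text{if }i=m-1,\end{cases}\qquad
a(i,u)=\begin{cases}(0,u+e_0)&\text{if }i=0,\\(i,u)&\text{if }i\neq0.\end{cases}$$
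Then $a_l$ acts by a translation on the fiber $\{i\}\times V$ with $i\equiv l\bmod m$, and trivially elsewhere. These involutions commute, so this is an action of $Q$. The words $\tilde t=t^m$ and $\tilde a=(at)^mt^{-m}=a_0\cdots a_{m-1}$ have length at most $3m$ and act in the same way on all fibers:
$$\tilde t(i,u)=(i,\sigma u),\qquad \tilde a(i,u)=(i,u+e_0).$$

Fix abelian groups $B_1,\dots,B_J$, each with a finite symmetric generating set whose elements we call $B_j$-letters. Let $F$ be their free product and $B$ their direct product. A \emph{block} is given by $m$ and $h$, integers $0<d_1<\dots<d_J<m$ and a finite quotient $\G$ of $F$. It is the group $G=\G\wr_XQ$, marked by $t$, $a$ and the $B_j$-letters, where a $B_j$-letter $\beta$ stands for $\beta\delta_{x_j}$ with $x_j=(d_j,0)$. The \emph{gap} $k$ of the block is the least difference between two of the numbers $0,d_1,\dots,d_J,m$. The same letters mark the group
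$$G_\infty=(\Z/2\Z\times B)\wr\Z,$$
where $a$ and the $B_j$-letters all act at the origin.

A word in the generators of $F$ is \emph{balanced} if it is trivial in $B$. Let $D(\G)\geq1$ be the least integer such that every element of $\G$ is represented by a word of length at most $D(\G)$, and every element of $[\G,\G]$ by a balanced word of length at most $D(\G)$.

\subsection{Words of small width}

When a word $\omega$ in $t^{\pm1}$, $a$ and the $B_j$-letters is read from left to right, the \emph{cursor} is the current exponent sum of $t$. A letter is \emph{read at} $l$ if the cursor equals $l$ at that moment. The \emph{width} of $\omega$ is the difference between the extreme values of the cursor. For $0\leq i<m$, let $W_i(\omega)$ be the word formed by the $B_j$-letters read at $i-d_j$, for $1\leq j\leq J$, in their order of appearance.

\begin{lemma}\label{local}
If $\omega$ has width less than $\min(d_1,m-d_J)$, then its lamp function in $G$ equals $W_i(\omega)$ at $(i,0)$ for each $i$, and is trivial elsewhere. Two words of width less than $k$ which are equal in $G_\infty$ are equal in $G$.
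\end{lemma}

\begin{proof}
A $B_j$-letter read at $l$ acts on the lamp at $gx_j$, where $g$ is the image in $Q$ of the preceding prefix. This $g$ is a product of elements $a_{l'}$, with $l'$ visited by the cursor, followed by $t^l$. Since $0<d_j+l-l'<m$ for all such $l'$, including $l'=0$, we get $gx_j=(d_j+l,0)$. This is the first claim. If the width is less than $k$, each $W_i(\omega)$ involves at most one factor $B_j$, and it represents the $B_j$-component of the lamp at $i-d_j$ in $G_\infty$. The image in $G_\infty$ also determines the image in $Q$.
\end{proof}

\begin{lemma}\label{parallel}
Let $W=(W_0,\dots,W_{m-1})$ be words of length at most $\ell$ in the generators of $F$. There is a word $\langle W\rangle$ of length at most $5m\ell$, whose cursor stays in $[-m,m]$, which is trivial in $Q$ and equals $\prod_iW_i\delta_{(i,0)}$ in $G$. In $G_\infty$, the $B_j$-component of its lamp at $i-d_j$ is that of the image of $W_i$ in $B$, and all other components are trivial.
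\end{lemma}

\begin{proof}
Make $\ell$ round trips $0\to-m\to m\to0$ with the cursor. During the $n$th trip, insert the $n$th letter of each $W_i$, if there is one, at cursor position $i-d_j$, where $B_j$ is the factor containing it. This letter acts at $t^{i-d_j}x_j=(i,0)$.
\end{proof}

\subsection{An infinite diagonal product of blocks}

Let $(G_s)_{s\geq1}$ be blocks with the same $B_1,\dots,B_J$, and index their parameters by $s$. The sequence is \emph{admissible} if $h_s<\infty$ and $k_{s+1}>2m_s$ for all $s$, and if each non-trivial element of each $B_j$ is non-trivial in $\G_s$ for all large $s$. In particular $k_s$ increases to infinity.

Let $\D_s$ be the diagonal product of the $G_{s'}$ for $s'\geq s$, that is, the marked group in which a word is trivial if and only if it is trivial in all these blocks. Put $\D=\D_1$. Lemma \ref{local} shows that a word trivial in all blocks of large index is trivial in $G_\infty$. So we have marked quotients $\D\to\D_s\to\D_{s+1}\to G_\infty$. The same lemma gives:
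\begin{equation}\label{narrow}
\text{two words of width less than $k_s$ which are equal in $G_\infty$ are equal in $\D_s$.}
\end{equation}

\begin{proposition}\label{metric}
There is a universal constant $C$ such that for every admissible sequence, every $g\in\D$ and every $s$,
$$|g|_\D\leq|g|_{\D_s}+C\sum_{s'<s}D(\G_{s'})\,|X_{s'}|.$$
\end{proposition}

\begin{proof}
It suffices to show that each element of the kernel of $\D_s\to\D_{s+1}$ has length at most $CD(\G_s)|X_s|$ in $\D_s$. We omit the index $s$ from the parameters. Such an element is trivial in $G_\infty$, so its image in $G_s$ is a lamp function $\phi:X\to\G$. A $B_j$-letter read at $l$ acts in the fiber over $d_j+l\bmod m$, and the $B_j$-letters read at any given $l$ have trivial sum. Therefore
\begin{equation}\label{fiber}
\prod_{u\in V}\phi(i,u)\in[\G,\G]\quad\text{for every }i.
\end{equation}
We need a short word which equals $\phi$ in $G_s$ and is trivial in $\D_{s+1}$.

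For any $W$, the commutator $[\langle W\rangle,\tilde a]$ has width at most $2m<k_{s+1}$ and is trivial in $G_\infty$, hence in $\D_{s+1}$ by (\ref{narrow}). In $G_s$ it is the function equal to $W_i$ at $(i,0)$ and to $W_i^{-1}$ at $(i,e_0)$. If all the $W_i$ are balanced, then $\langle W\rangle$ itself is trivial in $\D_{s+1}$, for the same reason.

List $V$ by the Gray code $u_0=0$, $u_n=u_{n-1}+e_{v(n)}$ for $1\leq n<2^h$, where $v(n)$ is the $2$-adic valuation. Let $g_1=e$ and $g_{n+1}=g_n\tilde a\,\tilde t^{\,v(n+1)-v(n)}$. By induction, $g_n(i,u)=(i,u_{n-1}+\sigma^{v(n)}u)$ for $1\leq n\leq2^h$. Consider
$$\Big(\prod_{n=1}^{2^h-1}g_n\,[\langle W^{(n)}\rangle,\tilde a]\,g_n^{-1}\Big)\;g_{2^h}\langle W^{(2^h)}\rangle g_{2^h}^{-1}.$$
The $n$th factor in the parentheses changes only the lamps at $(i,u_{n-1})$ and $(i,u_n)$. Choose $W^{(1)},W^{(2)},\dots$ successively so that after the $n$th factor the lamps at $(i,u_{n-1})$ agree with $\phi$. By (\ref{fiber}), the errors left at the points $(i,u_{2^h-1})$ lie in $[\G,\G]$, and we correct them with balanced words $W_i^{(2^h)}$. The result equals $\phi$ in $G_s$ and is trivial in $\D_{s+1}$. All the $W_i^{(n)}$ can be taken of length at most $D(\G)$. Since $\sum_{n\leq2^h}v(n)\leq2^h$, the words $g_n^{-1}g_{n+1}$ and $g_{2^h}^{-1}$ have total length $O(m2^h)$ after cancellation. The whole word has length $O(D(\G)m2^h)$.
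\end{proof}

\section{Random walks on Schreier graphs, lamplighters and lattices}\label{s3}

\subsection{Inverted orbits}

Let $\bar Z_n$ be a random walk on $Q$ and let $o=(d,0)\in X$. Denote by $T$ the first $j\geq1$ with $\bar Z_jo=o$. Counting each point at its last appearance gives
\begin{equation}\label{last}
\E\,\#\{\bar Z_0o,\dots,\bar Z_{n-1}o\}=\sum_{j=0}^{n-1}\P(T>j)=\E\min(T,n).
\end{equation}

\begin{lemma}\label{orbit}
We have $\E\min(T,n)\geq c\min(n/m,|X|)$ for all $n\geq1$, where $c$ depends only on the step distribution on $Q$.
\end{lemma}

\begin{proof}
Assume $n\geq2$ and put $z=1-\frac1n$. The process $\bar Z_j^{-1}o$ is a Markov chain on $X$ with a symmetric kernel $P$ and return time $T$. Let $\psi=\sum_{j\geq0}z^jP^j\one_o$. Then $\|\psi\|_1=n$, and the renewal equation gives
$$\frac1{\psi(o)}=1-\E z^T\leq\frac{\E\min(T,n)}n.$$
Put $\mathcal D=\|\psi\circ t-\psi\|_2+\|\psi\circ a-\psi\|_2$. As $t$ and $a$ are products of elements of the support,
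$$\mathcal D^2\leq C\langle\psi,(I-P)\psi\rangle\leq2C\langle\psi,(I-zP)\psi\rangle=2C\psi(o).$$

For finite $j\leq h$, let $A_j=\{0\}\times\operatorname{span}(e_0,\dots,e_{j-1})$. The sets $t^iA_j$, $0\leq i<m$, are disjoint. By Cauchy-Schwarz, the means of $\psi$ on $A_j$ and on $t^iA_j$ differ by at most $\sqrt m\,2^{-j/2}\mathcal D$ for $0\leq i\leq m$. Its means on $t^mA_j$ and on $at^mA_j$ differ by at most $2^{-j/2}\mathcal D$, and for $j<h$ these two sets partition $A_{j+1}$. Start from $\{o\}=t^dA_0$ and sum the geometric series. We find that $\psi(o)$ is within $C\sqrt m\,\mathcal D$ of the mean of $\psi$ on $\bigcup_{0\leq i<m}t^iA_j$, which is at most $n/(m2^j)$. Taking $j=h$, or $j\to\infty$ if $h=\infty$, gives $\psi(o)\leq n/|X|+C\sqrt{m\psi(o)}$. Hence $\psi(o)\leq2n/|X|+Cm$.
\end{proof}

\subsection{Finite abelian lamp-groups}

\begin{lemma}\label{diffusive}
Assume that $B$ is finite, and let $\mu$ be a step distribution on $\D$ with finite second moment. There is $C$ such that $\E|Z_n|_{\D_s}\leq C(\sqrt n+n/k_s)$ for all $n$ and $s$.
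\end{lemma}

\begin{proof}
As $B$ is finite, a word of width $w$ is equal in $G_\infty$ to a word of the same width and of length at most $C(w+1)$. If $w<k_s$, the two are equal in $\D_s$ by (\ref{narrow}).

Write each step as a geodesic word of $\D$. Let $M_n$ be the largest absolute value of the cursor of $Z_1,\dots,Z_n$, plus the largest length of the first $n$ steps. The resulting word for $Z_n$ has width at most $2M_n$, and $\E M_n^2\leq Cn$ by Doob's inequality. Let $\tau$ be the first $j$ with $M_j\geq k_s/2$. For $j\leq n$ we have $|Z_{\min(j,\tau)}|_{\D_s}\leq C(M_n+1)$. By the strong Markov property, $\ell(n)=\max_{j\leq n}\E|Z_j|_{\D_s}$ satisfies
$$\ell(n)\leq C\sqrt n+\P(\tau\leq n)\,\ell(n).$$
For $n\leq ck_s^2$ the probability is at most $\frac12$, so $\ell(n)\leq2C\sqrt n$. Subadditivity gives $\ell(n)\leq Cn/k_s$ for larger $n$. (If $ck_s^2<1$, use the trivial bound $\ell(n)\leq nL_\mu(1)$.)
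\end{proof}

\subsection{Coloring an anisotropic path}

Let $\be_1,\dots,\be_{10}$ be the standard basis of $\Z^{10}=\Z^5\times\Z^5$. For an integer $R\geq2$, set
\begin{align*}
U&=\{\pm\be_1,\dots,\pm\be_{10}\}\cup\{\pm R\be_1,\dots,\pm R\be_5\},\\
U'&=\{\pm\be_1,\dots,\pm\be_{10}\}\cup\{\pm R\be_6,\dots,\pm R\be_{10}\}.
\end{align*}
Let $(\xi_j,\eta_j)$ be the random walk with steps uniform on $U$. Let $\chi(n)$ be the least number of colors needed to color $\{0,\dots,n-1\}$ so that distinct times $j,j'$ of the same color satisfy $\|\xi_j-\xi_{j'}\|>\|\eta_j-\eta_{j'}\|$, in Euclidean norm.

\begin{lemma}\label{color}
For every $\delta\in(0,1)$ there exist $R$ and $C$ such that $\P(\chi(n)>n^\delta)\leq Cn^{-2}$ for all $n$.
\end{lemma}

By symmetry, the same holds for $U'$ with the roles of $\xi$ and $\eta$ exchanged.

\begin{proof}
Let $p=4/\delta$ and fix an integer $N\geq3$ with $6N^{1/p}\leq N^{\delta/2}$. Cut $\{0,\dots,Nn-1\}$ into $N$ intervals of $n$ integers. Call a pair of distinct non-adjacent intervals \emph{bad} if there are $j$ in one and $j'$ in the other with $\|\xi_j-\xi_{j'}\|\leq\|\eta_j-\eta_{j'}\|$. By Donsker's theorem, the upper limit as $n\to\infty$ of the probability that there is a bad pair is at most
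$$\P\Big(\sqrt{1+R^2}\min_{|x-y|\geq1}\|w_x-w_y\|\leq\max_{x,y}\|w'_x-w'_y\|\Big),$$
where $w,w'$ are standard Brownian motions in $\mathbb R^5$ and $x,y\in[0,N]$. Brownian motion in $\mathbb R^5$ almost surely has no double point (Kakutani \cite{K}), so this tends to $0$ as $R\to\infty$. Fix $R$ and $n_0$ so that for $n\geq n_0$ a bad pair exists with probability at most $N^{-p}$.

Let $\chi_i$ be the number of colors needed for the $i$th interval alone. It has the law of $\chi(n)$. Let $E_i$ be the event that some bad pair lies entirely before, or entirely after, the $i$th interval. Then $E_i$ and $\chi_i$ depend on disjoint sets of increments, so they are independent.

If some $E_i$ fails, then five disjoint palettes of $\max_l\chi_l$ colors suffice: two used alternately on the intervals before the $i$th, two used alternately on those after it, and one for the $i$th. If all the $E_i$ hold, give each interval its own palette. Thus
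$$\chi(Nn)\leq5\max_i\chi_i+\sum_i\chi_i\one_{E_i}.$$
For $n\geq n_0$ this gives $\|\chi(Nn)\|_p\leq(5N^{1/p}+1)\|\chi(n)\|_p\leq N^{\delta/2}\|\chi(n)\|_p$. As $\chi$ is non-decreasing and $\chi(n)\leq n$, we obtain $\|\chi(n)\|_p\leq Cn^{\delta/2}$ for all $n$. Markov's inequality concludes.
\end{proof}

\section{Proof of Theorem \ref{all}}\label{s4}

Clearly (3) implies (1).

\subsection{Necessity of concavity}

Assume (1) and write $L=L_\mu$. We have $L(n)\geq c\sqrt n$: this is \cite{LP} for amenable groups, and on non-amenable groups the speed is linear. For $j\leq n$, let $g,g',g''$ be independent with laws $\mu^{*j}$, $\mu^{*j}$, $\mu^{*(n-j)}$. The inequality $|g^{-1}g'|\leq|g''g|+|g''g'|$ gives $L(2j)\leq2L(n)$. Hence $L^*(n)=\max_{j\leq n}L(j)$ is at most $2L(n)+L(1)$, and $L^*\asymp L$. Since $L^*$ is non-decreasing and subadditive, the concave function
$$f_1(x)=\inf_{j\geq1}\,(1+x/j)L^*(j)$$
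satisfies $L^*(\lceil x\rceil)\leq f_1(x)\leq2L^*(\lceil x\rceil)$ for $x>0$. A multiple of $f_1$ gives (2).

\subsection{The entropy of one block}\label{oneblock}

To show that (2) implies (3), take $J=1$ and $B=\G=\Z/3\Z=\langle b\rangle$, and use blocks with $m=2k$ and $d_1=k$. These blocks and their diagonal products are $3$-solvable. They are generated by $t$ and $ab$, because $a$ and $b$ commute and have coprime orders.

Let $\mu$ be a step distribution with finite second moment on such a group. Choose $p$ such that $\nu=(\frac12\delta_e+\frac12\mu)^{*p}$ charges $e$, $b$ and $b^2$. Entropy is subadditive and non-decreasing in time, so conditioning on the number of lazy steps gives the first inequality in
\begin{equation}\label{HL}
\tfrac1pH_\nu(n)-\log(n+1)\leq H_\mu(n)\leq C(L_\mu(n)+1).
\end{equation}
The second is Gibbs' inequality for the summable weight $e^{-C|g|}$. We claim that every block of the product satisfies
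\begin{equation}\label{entropy}
H_\nu(n)\geq c\min(n/k,|X|),
\end{equation}
where $c$ depends only on $\nu$.

Indeed, there is $\e>0$ such that a step of law $\nu$ can be sampled as follows: with probability $\e$ it is \emph{free}, that is uniform on $\langle b\rangle$, and otherwise it follows some other law. Condition on the set of free times and on the other steps. This determines the projection $\bar Z_j$ of the walk on $Q$. The lamps at the distinct points $\bar Z_jx_1$, with $j\leq n$ free, are then independent and uniform. Counting the free times $j$ such that $\bar Z_jx_1$ does not reappear up to time $n$, as in (\ref{last}), we see that the expected number of these points is at least $\e\,\E\min(T,n)$. Lemma \ref{orbit} gives (\ref{entropy}).

\subsection{The choice of parameters}

We may assume $f=f_0$. Then $f(x)$ and $x/f(x)$ are continuous and non-decreasing for $x>0$. If $x/f(x)$ is bounded, then $f\asymp n$, and a single block with $h=\infty$ satisfies (3) by (\ref{HL}) and (\ref{entropy}).

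Otherwise, choose a real $n_1\geq1$ with $f(n_1)\leq n_1$. Put $\kappa_s=n_s/f(n_s)$, and let $n_{s+1}$ be the least real number such that
\begin{equation}\label{eight}
f(n_{s+1})\geq8f(n_s)\quad\text{and}\quad\kappa_{s+1}\geq8\kappa_s.
\end{equation}
One of these is an equality. (This is a standard way to discretize a concave function; compare the appendix of \cite{BZ}.) The hypothesis $f(x)\geq\sqrt x$ gives $1\leq\kappa_s\leq f(n_s)$. Let $k_s$ and $v_s$ be the least powers of $2$ with $k_s\geq\kappa_s$ and $v_s\geq4f(n_s)$. Put $m_s=2k_s$ and define $h_s\geq1$ by $|X_s|=m_s2^{h_s}=v_s$. Then $k_{s+1}\geq8k_s$ and $v_{s+1}\geq8v_s$. The sequence of blocks is admissible. Let $\D$ be its diagonal product.

Let $n_s\leq n\leq n_{s+1}$. Proposition \ref{metric} and Lemma \ref{diffusive}, both at index $s+1$, give
$$L_\mu(n)\leq C\Big(\sqrt n+\frac n{\kappa_{s+1}}+f(n_s)\Big)\leq3Cf(n).$$
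Inequality (\ref{entropy}) for the blocks $s$ and $s+1$ gives $H_\nu(n)\geq c\max(f(n_s),n/\kappa_{s+1})$. If the first inequality of (\ref{eight}) is an equality, then $f(n)\leq8f(n_s)$. If the second is, then $f(n)\leq n/\kappa_s=8n/\kappa_{s+1}$. In both cases $H_\nu(n)\geq cf(n)$. As $f(n)\geq\sqrt n$, we conclude from (\ref{HL}) that $L_\mu(n)$ and $H_\mu(n)$ are comparable to $f(n)$ for large $n$. All three are positive for every $n\geq1$, so (3) holds. \qed

\section{Proof of Theorem \ref{unstable}}\label{s5}

Fix $\e=\frac1{100}$, and let $R$ be given by Lemma \ref{color} with $\delta=\e/16$. Take $J=35$. Let $B_1=\langle b\rangle$ and $B_3,\dots,B_{35}$ be infinite cyclic with their standard generators, and let $B_2=\Z^{10}$ with set of letters $U\cup U'$. The blocks will depend on a large power of two $r$, through
$$q=r^2,\qquad k=r^4,\qquad K=r^8,\qquad\text{and a prime $p$ with }r^{17}<p<2r^{17}.$$
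Constants do not depend on $r$.

\subsection{The lamp-group}

Let $Y=(\Z/p\Z)^{10}$. Represent its elements by vectors $(\xi,\eta)\in\Z^5\times\Z^5$ with coordinates in $(-p/2,p/2)$, and set
$$\mathcal E=\{(y,y')\in Y\times Y\ :\ y-y'=(\xi,\eta)\text{ with }\|\xi\|\leq\|\eta\|\}.$$
This set contains the diagonal and is invariant under translations. We view $\F_p^{\mathcal E}$ as the space of $Y\times Y$ matrices whose entries outside $\mathcal E$ have been erased. For $v,w\in\F_p^Y$, let $v\otimes w$ and $\diag(v)$ denote the restrictions to $\mathcal E$ of the matrix $(v(y)w(y'))$ and of the diagonal matrix with entries $v(y)$. Let $\mathcal H$ be the group $\F_p^Y\times\F_p^Y\times\F_p^{\mathcal E}$ with product
$$(v,w,z)(v',w',z')=(v+v',\,w+w',\,z+z'+v\otimes w').$$
We identify $z$ with the central element $(0,0,z)$, so that $[(v,0,0),(0,w,0)]=v\otimes w$. The group $Y$ acts on $\mathcal H$ by translation. We map $F$ to $(\mathcal H\rtimes Y)\wr(\Z/2q\Z)$ as follows.
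\begin{itemize}
\item The letter $b$ goes to $\diag(\one_0)$ at site $0$.
\item The group $B_2$ goes to $Y$ at site $0$, by reduction modulo $p$.
\item The generators of $B_3,\dots,B_{35}$ go to the following $33$ elements: the shift $\rho$ of $\Z/2q\Z$; the elements $(\one_0,0,0)$ and $r\be_i$ at site $0$; the elements $(0,\one_0,0)$, $\be_i$ and $r\be_i$ at site $q$. Here $1\leq i\leq10$.
\end{itemize}
The image $\G=\G(r)$ is a finite $4$-solvable group.

\begin{lemma}\label{diam}
There is a constant $C_0$ such that $D(\G)\leq r^{C_0}$.
\end{lemma}

\begin{proof}
Both $\ell=\log_2|\G|$ and the exponent $\ell'$ of $\G$ are bounded by a fixed power of $r$. We claim that each term $\G^{(i)}$ of the derived series is generated by words of length $O(\ell)$, balanced if $i\geq1$. Indeed, $\G^{(i+1)}$ is the normal closure in $\G$ of the commutators of generators of $\G^{(i)}$. The subgroups generated by the conjugates of these commutators by words of length at most $n$ increase with $n$. Two consecutive ones agree for some $n\leq\ell$, and this subgroup is normal. The claim follows by induction.

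At most $\ell$ of these generators are needed to generate the abelian group $\G^{(i)}/\G^{(i+1)}$. So each of its elements is represented by a word of length $O(\ell^2\ell')$, balanced if $i\geq1$. There are at most four such quotients.
\end{proof}

The next two lemmas show that the cost of writing a diagonal matrix depends on the position of its support relative to $\mathcal E$.

\begin{lemma}\label{short}
Let $M\geq1$ and $W=b^{\beta_0}\alpha_1b^{\beta_1}\cdots\alpha_Nb^{\beta_N}$, where $\beta_i\in\Z$ and $\alpha_i\in B_2$ satisfy
$$N\leq Mr^4,\qquad|\beta_i|,\ \|\alpha_i\|\leq Mr^2,\qquad\Big|\sum\beta_i\Big|,\ \Big\|\sum\alpha_i\Big\|\leq Mr^4.$$
Let $y_i=\alpha_1+\dots+\alpha_i\in Y$. Assume that $\{0,\dots,N\}$ has a coloring with at most $M$ colors such that $(y_i,y_j)\notin\mathcal E$ whenever $i\neq j$ have the same color. Then some word of length at most $CM^3r^5$ has the same images as $W$ in $\G$ and in $B$.
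\end{lemma}

\begin{proof}
The image of $W$ in $\G$ is $\diag(\sum\beta_i\one_{y_i})\,y_N$ at site $0$. At site $0$ as well as at site $q$, each $\alpha_i$ is a product of $O(Mr)$ generators $\pm\be_j$, $\pm r\be_j$. Let $v=\sum c_i\one_{y_i}$ with integers $|c_i|\leq Mr$. By visiting $y_0,\dots,y_N$ and retracing the path, we write $(v,0,0)$ at site $0$, or $(0,v,0)$ at site $q$, with $O(M^2r^5)$ letters. Conjugation by $\rho^q$ brings the latter to site $0$ with $2q$ more letters. So for two such vectors $v,w$, the element $v\otimes w$ at site $0$ is represented by a balanced word of length $O(M^2r^5)$.

Write $\beta_i=r\beta_i'+\beta_i''$ with $|\beta_i'|,|\beta_i''|\leq Mr$. For a color class $I$, the entries $(y_i,y_j)$ with $i\neq j$ in $I$ are erased. Hence
$$\diag\Big(\sum_{I}\beta_i\one_{y_i}\Big)=\Big(\sum_I\beta_i'\one_{y_i}\Big)\otimes\Big(\sum_Ir\one_{y_i}\Big)+\Big(\sum_I\beta_i''\one_{y_i}\Big)\otimes\Big(\sum_I\one_{y_i}\Big).$$
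Multiplying over the colors, we represent $\diag(\sum\beta_i\one_{y_i})$ by a balanced word of length $O(M^3r^5)$.

It remains to restore the image in $B$. Let $\beta=\sum\beta_i$. The element $b^{-\beta}=(-\beta\one_0)\otimes\one_0$ of $\G$ is represented by a balanced word of length $O(|\beta|+q)$. Append this word, then $b^\beta$, then a shortest word in $B_2$-letters for $\sum\alpha_i$. This adds $O(Mr^4)$ letters.
\end{proof}

\begin{lemma}\label{long}
Let $A\subset Y$ satisfy $A\times A\subset\mathcal E$, and let $\zeta:Y\to\Z$ satisfy $q\leq|\zeta(y)|\leq p/2$ for $y\in A$. If $\gamma\in\G$ is conjugate to the element $\diag(\zeta)$ at site $0$, then $|\gamma|_\G\geq\frac q2(|A|-1)$.
\end{lemma}

\begin{proof}
Conjugation only translates $\zeta$ and changes the site. After translating $A$ and $\zeta$, we may assume that $\gamma$ has lamp $\diag(\zeta)$ at some site $l\in\Z/2q\Z$. Take a word of length $\ell$ for $\gamma$. The lamp at $l$ is the ordered product of the generators of site $0$ read when the exponent sum of $\rho$ is $l$ modulo $2q$, and of the generators of site $q$ read when it is $l-q$. Passing from one kind to the other takes at least $q$ letters $\rho^{\pm1}$. So the generators of site $q$ form at most $1+\ell/q$ runs in this product.

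Move all the factors from $Y$ to the right. Each run from site $q$ becomes an element $(0,w,0)$, and each run from site $0$ becomes an element $(v,0,z)$ with $z$ diagonal. By the product rule,
$$\diag(\zeta)=\diag(\beta)+\sum_jv_j\otimes w_j,$$
where the sum has at most $1+\ell/q$ terms, and $\beta$ is a sum of at most $\ell$ vectors $\pm\one_y$. No entry of $A\times A$ is erased, so the $A\times A$ matrix $\diag(\zeta-\beta)$ has rank at most $1+\ell/q$ over $\F_p$. On the other hand, $\beta(y)\equiv\zeta(y)\bmod p$ for at most $\ell/q$ points $y\in A$. Thus $|A|-\ell/q\leq1+\ell/q$.
\end{proof}

\subsection{The diagonal product and its two generating sets}\label{two}

Let $\theta\geq48$. Let $G(r)$ be the block with lamp-group $\G(r)$ and
$$d_1=K,\qquad d_2=K+k,\qquad d_j=jK\ \ (3\leq j\leq35),\qquad m=36K,$$
where $h$ is chosen so that $r^\theta\leq|X|<2r^\theta$. Its gap is $k$. If $r_1$ is large and $r_{s+1}=r_s^3$, then the sequence $G_s=G(r_s)$ is admissible, because $k_{s+1}=r_s^{12}>72r_s^8$ and because $p$ and $q$ tend to infinity. Let $\D$ be its diagonal product.

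Let $S\subset\D$ consist of $e$, $t^{\pm1}$, $a$, the $B_j$-letters for $j\neq2$, and the set $U$. Define $S'$ in the same way with $U'$ in place of $U$. The listed elements are distinct, as they are distinct in $G_\infty$.

Consider an infinite sequence of independent letters, uniform on $S$ or on $S'$. Its cursor is a lazy simple random walk. Its \emph{skeleton} is what remains when each $B_j$-letter is replaced by the index $j$. Given the skeleton, the values of the $B_j$-letters are independent, bounded and symmetric. The \emph{main strand} at $l\in\Z$ is the infinite word formed by the $B_1$-letters read at $l$ and the $B_2$-letters read at $l-k$. For each $j\geq3$, the word formed by the $B_j$-letters read at $l$ is also called a strand at $l$. A \emph{run} of a main strand is a maximal subword of consecutive letters from one factor.

\begin{fact}\label{ruin}
Condition on the past at a time when a letter of a strand at $l$ is read.
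\begin{enumerate}
\item For $K/4\leq d\leq K$, the probability that the cursor reaches distance $d$ from $l$ before the next letter of the strand lies between $c/K$ and $C/K$.
\item For a main strand, the probability that the next letter starts a new run lies between $c/k$ and $C/k$, and depends only on the factor of the current letter.
\end{enumerate}
\end{fact}

\begin{proof}
Whenever the cursor is at one of the one or two sites of the strand, the next step gives a letter of the strand with probability bounded below. By the gambler's ruin formula, that step starts an excursion reaching distance $d$ before returning to these sites with probability comparable to $1/K$. It starts a crossing to the other site with probability comparable to $1/k$. Both claims follow by the strong Markov property.
\end{proof}

\subsection{The slow walk}

\begin{proposition}\label{slow}
For the walk with steps uniform on $S$ and for $r=r_s$, we have $\E|Z_n|_{\D_s}\leq r^{16}+Cnr^{-3+4\e}$ for all $n$.
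\end{proposition}

\begin{proof}
Let $n_0=\lfloor r^{16-\e}\rfloor$. By subadditivity it suffices to prove that $\E|Z_{n_0}|_{\D_s}\leq Cr^{13+3\e}$. Let $\omega$ be the word formed by the first $n_0$ steps. Outside an event of probability $O(r^{-24})$, the following hold at all sites $l$ with $|l|\leq K/2$.
\begin{enumerate}
\item[(a)] The cursor of $\omega$ stays in $[-K/4,K/4]$.
\item[(b)] Each strand at $l$ has at most $r^{8+\e/2}$ letters in $\omega$.
\item[(c)] The first $\lfloor r^{8+\e/2}\rfloor$ letters of the main strand at $l$ form at most $r^{4+\e}$ runs, each of at most $r^{4+\e}$ letters.
\item[(d)] For all $j$ and $\ell$, any $\ell$ consecutive $B_j$-letters of $\omega$ read at $l$ have a sum of norm at most $r^{\e/2}\sqrt\ell$.
\item[(e)] The walk on $\Z^{10}$ formed by the $B_2$-letters read at $l$ has $\chi(r^{16})\leq r^\e$.
\end{enumerate}
Indeed, (a) follows from the maximal form of Hoeffding's inequality, (b) from (a) and Fact \ref{ruin}(1) with $d=K$, (c) from Fact \ref{ruin}(2) and Chernoff's bound, and (d) from Hoeffding's inequality given the skeleton. Each of these involves polynomially many events of probability at most $C\exp(-cr^{\e/2})$. By Lemma \ref{color}, (e) fails with probability $O(r^{-32})$ at each of the $O(r^8)$ sites. The exceptional event contributes $O(n_0r^{-24})$ to the expectation, which is negligible.

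Assume (a)--(e). By (a), Lemma \ref{local} applies to $\omega$, and each non-empty $W_i(\omega)$ is a prefix of a strand at a site $l$ with $|l|\leq K/4+k$. If this is not a main strand, then $W_i(\omega)$ reduces in $F$ to length at most $r^{4+\e}$, by (b) and (d). If it is a main strand, group its letters into runs. By (b), (c) and (d), the numerical hypotheses of Lemma \ref{short} hold with $M=r^\e$. The points $y_0,\dots,y_N$ are positions at distinct times of a walk as in (e), and the coordinates of their differences are at most $Rn_0<p/2$. So the coloring hypothesis holds too. In all cases there is a word $W_i'$ of length at most $Cr^{5+3\e}$ with the same images as $W_i(\omega)$ in $\G$ and in $B$.

Let $\omega_Q$ be a word in $t^{\pm1},a$ of length $O(K)$, with cursor in $[-K/4,K/4]$, equal to $\omega$ in $Q$. By Lemmas \ref{local} and \ref{parallel}, the words $\omega$ and $\langle W'\rangle\omega_Q$ are equal in $G_s$ and in $G_\infty$. Both have width at most $2m<k_{s+1}$, so they are also equal in $\D_{s+1}$ by (\ref{narrow}). Hence they are equal in $\D_s$, and the second has length at most $Cmr^{5+3\e}\leq Cr^{13+3\e}$.
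\end{proof}

\subsection{The fast walk}

\begin{proposition}\label{fast}
For the walk with steps uniform on $S'$ and for $r=r_s$ large, we have $\E|Z_n|_\D\geq cnr^{-2-2\e}$ whenever $4r^{17}\leq n\leq r^\theta$.
\end{proposition}

\begin{proof}
Let $\phi_n$ be the lamp function of $Z_n$ in $G_s$, and $\bar Z_n$ its image in $Q$. A generator changes at most one lamp, and does so by a generator of $\G$. So $|Z_n|_\D\geq\sum_{x\in X}|\phi_n(x)|_\G$. Let $\tau_x$ be the first $j\geq0$ with $\bar Z_jx_1=x$. By (\ref{last}) and Lemma \ref{orbit}, $\sum_x\P(\tau_x<n/2)\geq cnr^{-8}$. It therefore suffices to prove that
\begin{equation}\label{onelamp}
\E|\phi_n(x)|_\G\geq cr^{6-2\e}\,\P(\tau_x<n/2).
\end{equation}

Condition on the walk up to time $\tau_x<n/2$. The later steps form a new sequence of independent letters, whose cursor we start at $0$. Let $\Sigma$ be its main strand at $0$. By Lemma \ref{local}, until this cursor reaches $\pm K/4$, the lamp at $x$ is multiplied on the right by the successive letters of $\Sigma$ and by nothing else. Let $\ell=\lfloor r^{8-\e}\rfloor$. For large $r$, the following hold together with probability at least $\frac12$.
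\begin{enumerate}
\item[(a)] The cursor reaches $\pm K/4$ within $r^{17}$ steps, but only after the first $\ell$ letters of $\Sigma$ have been read.
\item[(b)] These $\ell$ letters contain at least $cr^{4-\e}$ runs of at least $k$ letters from $B_1$.
\item[(c)] The times $0,\dots,\ell$ of the walk $(\xi_j,\eta_j)$ formed by the $B_2$-letters of $\Sigma$ can be colored with at most $r^\e$ colors, so that distinct times $j,j'$ of the same color satisfy $\|\xi_j-\xi_{j'}\|<\|\eta_j-\eta_{j'}\|$.
\end{enumerate}
Indeed, (a) fails with probability at most $CK^2/r^{17}+C\ell/K$, by Markov's inequality and Fact \ref{ruin}(1). By Fact \ref{ruin}(2), given the factor of the first letter, the run lengths are independent geometric variables with means comparable to $k$. So (b) holds with probability tending to $1$, by Chebyshev's inequality. Finally (c) is Lemma \ref{color} for $U'$.

These events do not involve the signs of the letters $b^{\pm1}$. Condition on everything except these signs, and assume (a)--(c). Distinct $B_1$-runs are preceded by distinct numbers of $B_2$-letters. Among the runs in (b) we can thus select at least $cr^{4-2\e}$ for which these numbers have the same color. Let $A_0\subset Y$ be the set of corresponding positions of the walk $(\xi_j,\eta_j)$. Since $R\ell<p/2$, these positions are distinct and $A_0\times A_0\subset\mathcal E$.

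Resample independently the signs of the first $k$ letters of each selected run. All these letters are read before time $n$. This replaces $\gamma=\phi_n(x)$ by an element $\gamma'$ with the same conditional law. The product of the first $\ell$ letters of $\Sigma$ is multiplied on the left by $\diag(\zeta)$ at site $0$, where $\zeta$ vanishes outside $A_0$, and $\zeta(y)$ is a sum of $2k$ independent signs for each $y\in A_0$. The factors of $\gamma$ before and after this product are unchanged, so $\gamma'\gamma^{-1}$ is conjugate to $\diag(\zeta)$ at site $0$. As $q=\sqrt k$, the set $A=\{y\in A_0:|\zeta(y)|\geq q\}$ has expected size at least $c|A_0|$. Under our conditioning, Lemma \ref{long} gives
$$2\,\E|\gamma|_\G\geq\E|\gamma'\gamma^{-1}|_\G\geq\frac q2\,(c|A_0|-1)\geq cr^{6-2\e}.$$
This proves (\ref{onelamp}).
\end{proof}

\subsection{Comparing the two walks at all times}

Put $\theta=2.8/(1-\lambda)$ and $\theta'=\theta+C_0+3$, where $C_0$ comes from Lemma \ref{diam} and does not depend on $\theta$. Choose $\lambda_0$ so that $\lambda\geq\lambda_0$ implies $\theta\geq48$ and $2.9/\theta'\geq2.8/\theta$.

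Let $\D$ be as in section \ref{two}. For large $n$, choose $s$ with $r_{s-1}^{\theta'}\leq n<r_s^{\theta'}$. Note that $r_s^{16}=r_{s-1}^{48}\leq r_{s-1}^\theta$. Propositions \ref{metric} and \ref{slow} and Lemma \ref{diam} give
\begin{equation}\label{upper}
L_S(n)\leq C\big(r_{s-1}^{\theta+C_0}+nr_s^{-2.9}\big)\leq C\big(n^{1-3/\theta'}+n^{1-2.9/\theta'}\big)\leq Cn^\lambda.
\end{equation}

Proposition \ref{fast} is strongest when $n$ is close to some $r_s^\theta$, so we interlace several sequences. Fix a large $s_0$. For $10\leq i\leq29$, let $\D^{(i)}$, $S^{(i)}$, $S'^{(i)}$ be given by section \ref{two} with $\log_2r_s=i\,3^{s+s_0}$. Let $\D^{(0)}$ be a group given by Theorem \ref{all}(3) for $f(n)=n^\lambda$, with a finite symmetric generating set $S^{(0)}=S'^{(0)}$ containing the identity. The direct product of these $21$ groups is $6$-solvable. The Cartesian products $\prod S^{(i)}$ and $\prod S'^{(i)}$, which we now call $S$ and $S'$, are symmetric, and they generate because each of their factors contains the identity. For the sum of the word metrics, the speed on the product is the sum of the speeds on the factors. By (\ref{upper}), $L_S\asymp n^\lambda$.

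Listed in increasing order, the numbers $i\,3^{s+s_0}$ have consecutive ratios at most $1.1$. So for every large $n$, some $\D^{(i)}$ has a block $G(r)$ with $n\leq r^\theta\leq n^{1.1}$. Then $n\geq r^{48/1.1}\geq4r^{17}$, and Proposition \ref{fast} gives
$$L_{S'}(n)\geq cnr^{-2.02}\geq cn^{1-2.222/\theta}.$$
For large $n$ this exceeds $n^{1-2.24/\theta}=n^{\lambda+\frac{1-\lambda}5}$, whichever word metric is used. \qed

\end{document}
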